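\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsbsy,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def \a {\alpha}
\def \d {\delta}
\def \g {\gamma}
\def \e {\varepsilon}
\def \l {\lambda}
\def \n {\nabla}
\def \w {\omega}
\def \p {\partial}
\def \bu {{\bf u}}
\def \bnu {\boldsymbol{\nu}}
\def \cW {\mathcal{W}}
\def \cO {\mathcal{O}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Rigidity of 3D homogeneous solutions to the Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


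\begin{abstract}
We classify stationary solutions to the Euler equation in $\R^3\setminus\{0\}$ that are homogeneous of degree $-\a$, $0<\a\leq 2$, and have velocity of class $H^1$ on the unit sphere. No symmetry is assumed. For $0<\a<2$ every such solution vanishes, and for $\a=2$ it is a point source or sink. This carries the planar classification of Luo and Shvydkoy over to three dimensions in this range, where it also proves a conjecture of Shvydkoy. In particular, there are no nonzero solutions of the Onsager-critical degree $-2/3$. Solutions with vorticity exist in the same class for all $\a<0$ and all $\a>2$, and $H^1$ cannot be replaced by $W^{1,q}$ for any $q<2$. At the remaining value $\a=0$ we show that analytic solutions, as well as $C^1$-solutions without stagnation points, are constant.
\end{abstract}

\maketitle

\section{Introduction}

A steady flow of an ideal incompressible fluid obeys the system
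\begin{equation}\label{see}
\begin{split}
\bu \cdot \n \bu + \n p & = 0, \\
\n \cdot \bu & = 0.
\end{split}
\end{equation}
For each $\a\in\R$ it is invariant under the scaling $(\bu,p)\to(\mu^\a\bu(\mu x),\mu^{2\a}p(\mu x))$, $\mu>0$. The solutions fixed by this scaling are the homogeneous ones,
\begin{equation}\label{homo}
\bu(x) = r^{-\a}\, U(x/r), \qquad p(x) = r^{-2\a} P(x/r), \qquad r=|x|.
\end{equation}
For $\a>0$ they are the simplest models of a point singularity. They also arise as candidates for the far field of a self-similar blow-up and for flows with anomalous energy flux.

In the plane, solutions with locally finite energy were classified by Luo and Shvydkoy \cite{ls}. One range of parameters left open there was settled in \cite{ls-add} by means of a result of Daskalopoulos and Savin \cite{ds}. In terms of the degree $\l=1-\a$ of the stream-function, only trivial flows exist for $0<\l<\frac12$, while non-trivial ones appear from $\l=\frac12$ on. The planar theory starts from the fact that $P$ must be constant on the circle, which reduces \eqref{see} to a Hamiltonian ODE.

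In $\R^3$ the profiles solve a nonlinear system of PDEs on the sphere, and much less has been known. Shvydkoy \cite{shv} found all the irrotational solutions. They are generated by spherical harmonics and occur for $\a\in\Z\setminus\{1\}$. He conjectured that for $\a>-1$ there are no other $C^1$-solutions, and proved this for the single value $\a=1$. He also proved it for two special classes of $C^2$-solutions: Beltrami flows with $\a\leq 2$, and axisymmetric flows with $0\leq\a\leq2$. Abe \cite{abe} showed that the conjecture fails for every $\a>2$ by constructing axisymmetric $C^1$-solutions with nonzero vorticity. He also constructed continuous solutions for $\a<0$, and obtained further rigidity results for flows whose vorticity has no radial component. Recently Abe, Sato and Xie \cite{asx} treated $\a=1$ in higher dimensions. To our knowledge, $\a=1$ has remained the only exponent for which 3D solutions were classified without a structural assumption.

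Our main result covers the whole range $0<\a\leq 2$, and needs less regularity than the conjecture allows. We call \eqref{homo} an \emph{$H^1$-solution} if $U\in H^1(\Sp;\R^3)$, $P\in L^1(\Sp)$, and \eqref{see} holds in the sense of distributions in $\R^3\setminus\{0\}$. We call it a \emph{$C^1$-solution} if in addition $U,P\in C^1(\Sp)$.

\begin{theorem}\label{t:main}
Let $(\bu,p)$ be an $H^1$-solution.
\begin{itemize}
\item[(i)] If $0<\a<2$, then $\bu=0$ and $p=0$.
\item[(ii)] If $\a=2$, then $\bu = c\,x/|x|^3$ and $p=-c^2/(2|x|^4)$ for some $c\in\R$.
\end{itemize}
\end{theorem}

Part (i) contains all the singular exponents that give locally finite energy, $0<\a<\frac32$, and among them the Onsager-critical one, $\a=\frac23$. Note that in \cite{ls} it is the stream-function that belongs to $H^1$, whereas here it is the velocity. A stronger assumption is unavoidable in 3D: the theorem is false with $W^{1,q}$ in place of $H^1$, for any $q<2$, see Section~\ref{s:examples}. The range of $\a$ is also the largest possible, up to the end-point $\a=0$.

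\begin{corollary}\label{c:iff}
Let $\a\neq0$. An $H^1$-solution with nonzero vorticity exists if and only if $\a<0$ or $\a>2$. Among positive $\a$, Shvydkoy's conjecture holds if and only if $\a\leq2$.
\end{corollary}

At the end-point we have a partial result.

\begin{theorem}\label{t:zero}
Let $(\bu,p)$ be a $C^1$-solution with $\a=0$. Suppose that $U$ has no zeros, or that $P$ has only finitely many critical values. Then $\bu$ is constant. In particular, $\bu$ is constant whenever $U$ is real analytic.
\end{theorem}

We do not resolve the conjecture for general $C^1$-solutions with $-1<\a\leq0$.

Two different mechanisms are behind Theorem~\ref{t:main}. For $0<\a<1$ the obstruction is topological. The tangential parts of velocity and vorticity, multiplied by suitable positive powers of the Bernoulli function, are divergence-free on $\Sp$. Their cross product must therefore have zero mean, yet it is itself a power of the Bernoulli function. This may be viewed as an integral version of Arnold's observation that compact regular Bernoulli surfaces are tori \cite{ak}. It reduces the problem to Beltrami flows, for which we adapt an identity from \cite{shv} to square integrable vorticity.

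For $1\leq\a\leq2$ we prove a minimum principle for the pressure. In the plane one has $\n\cdot(|\bu|^{-2}\n p)=0$ away from stagnation points. Gui, Li, Xie and Xu \cite{glxx} recently used this equation to reprove the rigidity theorems of Hamel and Nadirashvili (see \cite{hn}) for $H^1$ flows. We use its counterpart on the sphere, which contains additional terms due to curvature and to the radial velocity. We show that, except for the point source, the tangential velocity cannot vanish where $P<0$, and that on this set the additional terms can be arranged to have a favorable sign.

Section~\ref{s:general} contains the equations on the sphere, the rules of calculus that we need at low regularity, and the examples that show sharpness. Theorem~\ref{t:main} is proved in Section~\ref{s:desc}, and Theorem~\ref{t:zero} in Section~\ref{s:zero}. In Section~\ref{s:summary} we tabulate the resulting classification and comment on the Onsager-critical case.

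\section{General identities and some examples}\label{s:general}

\subsection{Euler equation on the sphere}
From now on $\n$, $\diver$, $\Delta$ denote the operators of the round sphere when they are applied to profiles. Integrals are taken over $\Sp$ unless indicated otherwise, and $s_\pm=\max\{\pm s,0\}$. Let $\bnu$ be the outward unit normal. For a tangent field $X$ we set $X^\perp=\bnu\times X$ and $\curl X=-\diver X^\perp$. We decompose
\[
U=v+f\bnu,\qquad v\cdot\bnu=0.
\]

It will be convenient to work in the space
\[
\cW=\bigcap_{1\leq q<2}W^{1,q}(\Sp)\supset H^1(\Sp).
\]
By the Sobolev embedding, $\cW\subset L^q$ for all $q<\infty$, and so $\cW$ is an algebra. It is also stable under composition with Lipschitz, piecewise $C^1$ functions, and the usual chain rule holds. We will repeatedly use the fact that the gradient of a Sobolev function vanishes a.e.\ on each of its level sets.

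Let $(\bu,p)$ be an $H^1$-solution. Then $\bu\cdot\n\bu$ is locally in $L^q$ away from the origin for all $q<2$. Hence $P\in\cW$, and \eqref{see} holds almost everywhere. The derivative of $U$ along a tangent vector $X$ is
\begin{equation}\label{dU}
\p_XU=\n_Xv+fX+\big(X\cdot(\n f-v)\big)\bnu .
\end{equation}
Since $\bu\cdot\n\bu=r^{-2\a-1}(\p_vU-\a fU)$ and $\n p=r^{-2\a-1}(\n P-2\a P\bnu)$, we arrive at the system of \cite{shv}:
\begin{align}
\diver v&=(\a-2)f,\label{e1}\\
v\cdot\n f&=|v|^2+\a f^2+2\a P,\label{e2}\\
\n_vv+(1-\a)fv&=-\n P.\label{e3}
\end{align}
By \eqref{e1}, for every $g\in\cW$,
\begin{equation}\label{parts}
\diver(gv)=v\cdot\n g-(2-\a)fg,\qquad\text{and so}\qquad \int v\cdot\n g=(2-\a)\int fg .
\end{equation}

\subsection{Vorticity and Bernoulli's law}
For smooth solutions the identities of this subsection can be found in \cite{shv}. We rederive them to make sure that they hold in our class. The vorticity is given by $\n\times\bu=r^{-\a-1}(\xi+\w\bnu)$, where
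\[
\w=\curl v,\qquad \xi=(1-\a)v^\perp-\n^\perp f .
\]
Both $\w$ and $\xi$ belong to $L^2$, and in the sense of distributions
\begin{equation}\label{divxi}
\diver\xi=-(1-\a)\w .
\end{equation}
We will use the Bernoulli function and its tangential part,
\[
B=|v|^2+f^2+2P,\qquad h=|v|^2+2P .
\]
They belong to $\cW$. Since $\xi^\perp=\n f-(1-\a)v$, equation \eqref{e2} says that
\begin{equation}\label{cross}
v\cdot\xi^\perp=v\cdot\n f-(1-\a)|v|^2=\a B .
\end{equation}
The pointwise identity $\n_vv=\frac12\n|v|^2+\w v^\perp$ turns \eqref{e3} into either of the formulas
\begin{align}
\tfrac12\n h&=(\a-1)fv-\w v^\perp,\label{gradh}\\
\tfrac12\n B&=(f\xi-\w v)^\perp.\label{gradB}
\end{align}
Taking scalar products with $v$ and $\xi$, and using \eqref{cross}, we obtain almost everywhere
\begin{equation}\label{transport}
v\cdot\n h=2(\a-1)f|v|^2,\qquad v\cdot\n B=2\a fB,\qquad \xi\cdot\n B=2\a\w B .
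\end{equation}
Finally, the curl of \eqref{gradh} gives $\diver(\w v)=(1-\a)\diver(fv^\perp)=(1-\a)(\xi\cdot v-f\w)$. Thus the distribution $v\cdot\n\w:=\diver(\w v)-\w\diver v$ is an integrable function, namely
\begin{equation}\label{vort}
v\cdot\n\w=f\w+(1-\a)\,\xi\cdot v .
\end{equation}

\subsection{Product and chain rules}
The profile $U$ is not assumed to be bounded, and $\xi$, $\w$ are only square integrable. The next two lemmas justify the operations that are not covered by \eqref{parts}.

\begin{lemma}\label{l:product}
Let $Z\in L^2$ be a tangent field with $\diver Z\in L^1$. Let $g\in\cW\cap L^\infty$ be such that $Z\cdot\n g\in L^1$ and $|\n g|\leq|U|G$ for some $G\in L^2$. Then
\[
\diver(gZ)=g\diver Z+Z\cdot\n g
\]
in the sense of distributions.
\end{lemma}
\begin{proof}
For $g\in H^1\cap L^\infty$ this follows by approximating $g$, in $H^1$ and a.e., by a uniformly bounded sequence of smooth functions. In general, let $\chi_n=\min\{1,(2-|U|/n)_+\}$. Then $\|\n\chi_n\|_{L^2}\leq C/n$ and $\chi_n|\n g|\leq2nG$. So $g\chi_n\in H^1\cap L^\infty$, and
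\[
\diver(g\chi_nZ)=\chi_n(g\diver Z+Z\cdot\n g)+gZ\cdot\n\chi_n .
\]
As $n\to\infty$ the last term tends to zero in $L^1$, and the others converge by dominated convergence.
\end{proof}

The following identity was used with $\Phi(s)=s^n$ for $C^2$-solutions in \cite[Section 3]{shv}.

\begin{lemma}\label{l:chain}
Suppose that $B$ is constant on an open set $\cO\subset\Sp$, and $\a B=0$ there. Then for every $\Phi\in C^1_c(\R)$ we have, in the sense of distributions on $\cO$,
\begin{equation}\label{beltrami}
\diver\big(f\Phi(\w)v\big)=(1-\a)|v|^2\big[\w\Phi'(\w)+\Phi(\w)\big]+f^2\big[\w\Phi'(\w)-(2-\a)\Phi(\w)\big].
\end{equation}
\end{lemma}
\begin{proof}
Let the subscript $\e$ denote mollification in a coordinate chart. The commutator lemma of DiPerna and Lions \cite[Lemma II.1]{dl} states that if $v\in W^{1,2}_{\rm loc}$ and $\w\in L^2_{\rm loc}$, then $v\cdot\n\w_\e-(v\cdot\n\w)_\e\to0$ in $L^1_{\rm loc}$. So $v\cdot\n\w_\e$ converges in $L^1_{\rm loc}$ to the right hand side of \eqref{vort}. Multiplying by $\Phi'(\w_\e)$ and passing to the limit, we find
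\[
\diver\big(\Phi(\w)v\big)=\Phi'(\w)\big(f\w+(1-\a)\xi\cdot v\big)-(2-\a)f\Phi(\w).
\]
The field $\Phi(\w)v$ is in $L^2$ and its divergence is in $L^{3/2}$. Approximating $f$ by smooth functions in $H^1\subset L^3$, we obtain
\[
\diver\big(f\Phi(\w)v\big)=\Phi(\w)\,v\cdot\n f+f\diver\big(\Phi(\w)v\big).
\]
On $\cO$ we have $v\cdot\n f=(1-\a)|v|^2$ by \eqref{cross}, and $f\xi=\w v$ by \eqref{gradB}. Substitution gives \eqref{beltrami}.
\end{proof}

To pass from compactly supported functions to powers we use the following approximation. Let $\g>0$, and let $\Phi(s)$ be one of $s_+^\g$, $s_-^\g$, $|s|^\g$. Fix $\zeta\in C_c^\infty(\R)$ equal to $1$ near $0$, and set $\Phi_n(s)=\Phi(s)\zeta(n^{-1}\log|s|)$, $\Phi_n(0)=0$. Then $\Phi_n\in C_c^1(\R)$, and pointwise
\begin{equation}\label{approx}
\Phi_n(s)\to\Phi(s),\qquad s\Phi_n'(s)\to\g\Phi(s),\qquad|\Phi_n(s)|+|s\Phi_n'(s)|\leq C|s|^\g,
\end{equation}
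with $C$ independent of $n$.

\subsection{An equation for the pressure}
We regard $\n v$ as the endomorphism $X\mapsto\n_Xv$ of the tangent plane.

\begin{lemma}\label{l:gauss}
Let $a\in C^1([0,\infty))$ be such that $a(s)$ and $a(s)+sa'(s)$ are bounded. Then, in the sense of distributions,
\begin{equation}\label{gauss}
\diver\big[a(|v|^2)(fv-\n P)\big]=|v|^2a(|v|^2)-2\big[a(|v|^2)+|v|^2a'(|v|^2)\big]\det\n v .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{e1} and \eqref{e3},
\begin{equation}\label{E}
fv-\n P=\n_vv-(\diver v)v=:E.
\end{equation}
We claim that \eqref{gauss}, written in terms of $E$, holds for every tangent field $v\in H^1$. Let $v$ be smooth first, and let $A=\n v$. Since the sphere has curvature $1$,
\[
\diver(\n_vv)=\tr A^2+v\cdot\n\diver v+|v|^2 .
\]
Hence $\diver E=\tr A^2-(\tr A)^2+|v|^2=|v|^2-2\det A$. By the Cayley--Hamilton theorem,
\[
E\cdot\n|v|^2=2v\cdot AE=2v\cdot\big(A^2-(\tr A)A\big)v=-2|v|^2\det A .
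\]
This proves the claim for smooth fields. If smooth fields converge to $v$ in $H^1$ and a.e., then both $a(|v|^2)E$ and the right hand side of \eqref{gauss} converge in $L^1$.
\end{proof}

Where $a(s)=1/s$, the right hand side of \eqref{gauss} equals $1$. This is the classical formula for the Gauss curvature in terms of a unit vector field, here $v/|v|$.

\subsection{Examples}\label{s:examples}
Let $\rho=\sqrt{x_1^2+x_2^2}$ and $\a\neq0$. The following solutions are well known, see \cite{shv}:
\begin{align}
\bu&=\rho^{-\a}(0,0,1), & p&=0 & &\text{(parallel shear flow)},\label{ex:psf}\\
\bu&=\rho^{-\a-1}(-x_2,x_1,0), & p&=-\tfrac1{2\a}\rho^{-2\a} & &\text{(rotation about an axis)}.\label{ex:rot}
\end{align}
The shear flow has nonzero vorticity. For $\a<1$ it is locally square integrable, and it solves $\n\cdot(\bu\otimes\bu)=0$, $\n\cdot\bu=0$ in the sense of distributions, because it does not depend on $x_3$. Its profile belongs to $W^{1,q}(\Sp)$ when $q(1+\a)<2$. So \eqref{ex:psf} is an $H^1$-solution for every $\a<0$. Moreover, given $1\leq q<2$, it is a nonzero weak solution with a $W^{1,q}$ profile for all $0<\a<\frac2q-1$. Thus the exponent $2$ in Theorem~\ref{t:main} cannot be replaced by a smaller one independent of $\a$. The flow \eqref{ex:rot} is a $C^1$-solution with nonzero vorticity for $\a\leq-1$.

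For every $\a>2$ there is an axisymmetric $C^1$-solution with nonzero vorticity, by \cite[Theorem 1.1(iii)]{abe}. Since the field $x/|x|^3$ is irrotational, Corollary~\ref{c:iff} follows from these examples and Theorem~\ref{t:main}.

\section{Description of solutions for $0<\a\leq2$}\label{s:desc}

In this section we prove Theorem~\ref{t:main}. Throughout, $(\bu,p)$ is an $H^1$-solution.

\subsection{Proof in the case $0<\a<1$}

\subsubsection{Vanishing of the Bernoulli function}
For $C^1$-solutions in this range it was shown in \cite{shv} that $B\leq0$, by following $B$ along the orbits of $v$. Using its transport along $\xi$ as well, we obtain more.

\begin{proposition}\label{p:B}
If $0<\a<1$, then $B=0$.
\end{proposition}
\begin{proof}
Let $\Phi\in C_c^1(\R)$. By \eqref{gradB} we have $|\n B|\leq2|U|(|\xi|+|\w|)$, and by \eqref{transport} we have $\xi\cdot\n B\in L^1$. So Lemma~\ref{l:product} applies to $Z=\xi$ and $g=\Phi(B)$. Together with \eqref{parts}, \eqref{divxi} and \eqref{transport}, it gives
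\begin{equation}\label{two}
\begin{split}
\diver\big(\Phi(B)v\big)&=f\big[2\a B\Phi'(B)-(2-\a)\Phi(B)\big],\\
\diver\big(\Phi(B)\xi\big)&=\w\big[2\a B\Phi'(B)-(1-\a)\Phi(B)\big].
\end{split}
\end{equation}
Fix a sign and consider the fields
\[
X=B_\pm^{\frac{2-\a}{2\a}}\,v,\qquad Y=B_\pm^{\frac{1-\a}{2\a}}\,\xi .
\]
Both exponents are positive because $0<\a<1$. Since $B\in L^q$ for all $q<\infty$, we have $X\in L^3$ and $Y\in L^{3/2}$. For the same reason we can insert the approximations \eqref{approx} of these two powers into \eqref{two} and pass to the limit by dominated convergence. The brackets tend to zero, and so
\[
\diver X=\diver Y=0 .
\]
The sphere is simply connected, hence $Y^\perp=\n\psi$ for some $\psi\in W^{1,3/2}$. Using \eqref{cross} we conclude that
\[
0=\int X\cdot\n\psi=\int B_\pm^{\frac{3-2\a}{2\a}}\,v\cdot\xi^\perp=\pm\a\int B_\pm^{\frac3{2\a}} .
\]
Thus $B_+=B_-=0$.
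\end{proof}

\subsubsection{Vanishing of the vorticity}
We can now apply Lemma~\ref{l:chain} with $\cO=\Sp$. Let us integrate \eqref{beltrami} over the sphere, with the approximations \eqref{approx} of $|s|^{2-\a}$ in place of $\Phi$. The right hand side is dominated by $C|U|^2|\w|^{2-\a}$, which is integrable by H\"older's inequality because $\a>0$. In the limit the second bracket disappears, and we are left with
\[
(1-\a)(3-\a)\int|v|^2|\w|^{2-\a}=0 .
\]
So $\w=0$ a.e.\ on $\{v\neq0\}$. On $\{v=0\}$ we have $\n v=0$ a.e. Hence $\w=0$ on the whole sphere, and \eqref{gradB} gives $f\xi=0$.

Almost everywhere on $\{f=0\}$ we have $\n f=0$. There \eqref{cross} gives $v=0$, and thus $\xi=0$. We have shown that $\xi=0$ on the whole sphere, that is, $\n f=(1-\a)v$. By \eqref{e1},
\[
-\Delta f=(1-\a)(2-\a)f .
\]
The number $(1-\a)(2-\a)$ lies strictly between the first two eigenvalues $0$ and $2$ of $-\Delta$. Therefore $f=0$. Then $v=0$, and $2P=B-|U|^2=0$.

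\subsection{Proof in the case $1\leq\a\leq2$}
In this range the exponent in the definition of $Y$ is no longer positive, and the above argument is not available. We work with the pressure instead.

\subsubsection{A lower bound on the tangential velocity}

\begin{lemma}\label{l:h}
Let $1\leq\a\leq2$. Then either $|v|^2+2P\geq0$ a.e., or $\a=2$ and the solution is the one given in Theorem~\ref{t:main}(ii).
\end{lemma}
\begin{proof}
In terms of $h$, equation \eqref{e2} reads $v\cdot\n f=\a h+\a f^2-(\a-1)|v|^2$. Hence
\begin{equation}\label{fdot}
v\cdot\n f<\a f^2\quad\text{a.e. on }\{h<0\}.
\end{equation}
Since $\n f=0$ a.e.\ on $\{f=0\}$, it follows that $f\neq0$ a.e.\ on $\{h<0\}$.

Let $F_\e(s)=s/\sqrt{s^2+\e^2}$, so that $F_\e'>0$ and $s^2F'_\e(s)\leq\e$. We apply \eqref{parts} to $g=h_-F_\e(f)$. With the help of \eqref{transport} and \eqref{fdot} we obtain
\[
\int_{\{h<0\}}fF_\e(f)\big[(2-\a)|h|+2(\a-1)|v|^2\big]=\int h_-F_\e'(f)\,v\cdot\n f\leq\a\e\int h_- .
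\]
As $\e\to0$, $fF_\e(f)$ increases to $|f|$, which is positive a.e.\ on $\{h<0\}$. Both terms in the bracket are non-negative. Consequently,
\[
(2-\a)|h|+2(\a-1)|v|^2=0\quad\text{a.e. on }\{h<0\}.
\]
If $\a<2$, this means that $\{h<0\}$ has measure zero.

If $\a=2$, then $v=0$ a.e.\ on $\{h<0\}$. By \eqref{gradh}, $\n h_-=0$, so $h_-$ is a constant. If this constant is not zero, then $v=0$ on the whole sphere and $P=h/2$ is constant. By \eqref{e2}, $f^2=-2P$. A function in $H^1(\Sp)$ that takes at most two values is constant, so $f=c$ and $P=-c^2/2$.
\end{proof}

\subsubsection{Minimum principle for the pressure}
The bound $|v|^2\geq-2P$ keeps $v$ away from zero on each set $\{P<-t\}$, $t>0$. On that set Lemma~\ref{l:gauss} gives
\[
\diver\frac{fv-\n P}{|v|^2}=1 .
\]
The field $-\n P$ points into the set along its boundary. So, were it not for the term $fv/|v|^2$, the divergence theorem would lead to a contradiction. We cancel this term on the boundary by subtracting $fv/(h+2t)$, and check that the divergence stays positive.

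\begin{proposition}\label{p:P}
Let $\a\geq1$ and $h\geq0$. Then $P\geq0$.
\end{proposition}
\begin{proof}
Fix $t>0$, and let $D=\{P<-t\}$ and $k=h+2t\geq2t$. We have
\begin{equation}\label{k}
|v|^2-k=-2(P+t),\qquad\text{and so}\qquad|v|^2>k\geq2t\quad\text{on }D .
\end{equation}
Choose $a\in C^1([0,\infty))$ with $a(s)=1/s$ for $s\geq t$, and define on the whole sphere
\[
J=a(|v|^2)(fv-\n P)-\frac{fv}{k}.
\]
By \eqref{E} the first term is bounded by $C|\n v|$, and by Lemma~\ref{l:gauss} its divergence is an integrable function equal to $1$ on $D$. As to the second term, $f/k\in\cW$, and \eqref{parts}, \eqref{e2}, \eqref{transport} give
\[
\diver\frac{fv}k=\frac{|v|^2+2\a P+2(\a-1)f^2}{k}-\frac{2(\a-1)f^2|v|^2}{k^2}.
\]
Thus $J\in L^2$ and $\diver J\in L^1$. In view of \eqref{k}, a.e.\ on $D$ we have
\begin{equation}\label{divJ}
\diver J=\frac{2t+2(\a-1)|P|}{k}+2(\a-1)f^2\,\frac{|v|^2-k}{k^2}\geq\frac{2t}k,
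\end{equation}
and
\begin{equation}\label{JP}
J\cdot\n P=-\frac{|\n P|^2}{|v|^2}+\frac{2(P+t)}{k|v|^2}\,f\,v\cdot\n P .
\end{equation}
By \eqref{e3}, $|\n P|\leq|v|\big(|\n v|+(\a-1)|f|\big)$. So both terms in \eqref{JP} are integrable on $D$.

For $\d>0$ let
\[
\eta_\d=\min\{1,(P+t)_-/\d\},\qquad D_\d=\{-t-\d<P<-t\}.
\]
Then $\eta_\d$ vanishes outside $D$, while $\n\eta_\d$ equals $-\n P/\d$ a.e.\ on $D_\d$ and zero a.e.\ elsewhere. Lemma~\ref{l:product} applies to $Z=J$ and $g=\eta_\d$. From \eqref{divJ}, \eqref{JP} and \eqref{k} we obtain
\[
\int\eta_\d\,\frac{2t}k\leq\int\eta_\d\diver J=\frac1\d\int_{D_\d}J\cdot\n P\leq\frac1{2t^2}\int_{D_\d}|f||v||\n P| .
\]
Let $\d\to0$. The sets $D_\d$ decrease to the empty set and $|f||v||\n P|\in L^1$, so the right hand side tends to zero. The left hand side increases to $\int_D2t/k$. Hence $D$ has measure zero. Since $t>0$ was arbitrary, $P\geq0$.
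\end{proof}

\subsubsection{End of the proof}
By Lemma~\ref{l:h} and Proposition~\ref{p:P} it remains to consider solutions with $P\geq0$. For $C^1$-solutions this case is excluded in \cite{shv} by a Riccati argument along orbits. In our setting we integrate \eqref{e2} and use \eqref{parts} with $g=f$:
\[
\int\big(|v|^2+2(\a-1)f^2+2\a P\big)=0 .
\]
All three terms are non-negative, so $v=0$ and $P=0$. Then $f=0$ by \eqref{e2}. Theorem~\ref{t:main} is proved. \qed

\section{Description of solutions for $\a=0$}\label{s:zero}

In this section $(\bu,p)$ is a $C^1$-solution with $\a=0$. Equations \eqref{e2} and \eqref{transport} become
\[
v\cdot\n f=|v|^2,\qquad v\cdot\n B=0 .
\]
In particular, \emph{every non-empty compact set invariant under the flow of $v$ contains a zero of $v$}, namely any point where $f$ attains its maximum over that set.

Let $N=\n v+f\Id$. This endomorphism is symmetric exactly where $\w=0$. By \eqref{e1} and \eqref{e3},
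\begin{equation}\label{N}
\tr N=0,\qquad N^2=-(\det N)\Id,\qquad Nv=-\n P .
\end{equation}
We have $\diver(fv)=|v|^2-2f^2$ and $\det\n v=\det N+f^2$. So Lemma~\ref{l:gauss} with $a=1$ gives, in the sense of distributions,
\begin{equation}\label{lap}
\Delta P=2\det N .
\end{equation}

\begin{lemma}\label{l:min}
Suppose that $P$ attains its minimum at a point $x_0$ with $U(x_0)\neq0$. Then $P$ is constant near $x_0$. If moreover $v(x_0)=0$, then $U$ is constant near $x_0$.
\end{lemma}
\begin{proof}
By \eqref{N}, $|v|^2\det N=v\cdot N\n P$. So if $v(x_0)\neq0$, then near $x_0$ equation \eqref{lap} takes the form $\Delta P=b\cdot\n P$ with a continuous field $b$. By the strong maximum principle for weak solutions \cite[Theorem 8.19]{gt}, $P$ is constant near $x_0$.

Now let $v(x_0)=0$. Replacing $U$ by $-U$ if necessary, we may assume that $f_0=f(x_0)>0$. Let $N_0=N(x_0)$. In normal coordinates $y$ centered at $x_0$ we have $v=(N_0-f_0\Id)y+o(|y|)$, and by \eqref{N},
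\[
\n P=My+o(|y|),\qquad M=(\det N_0)\Id+f_0N_0 .
\]
As $\e\to0$, the non-negative functions $\e^{-2}(P(\e y)-P(0))$ converge locally in $C^1$ to a function with gradient $My$. So $M$ is symmetric and non-negative. It follows that $N_0$ is symmetric, and $2\det N_0=\tr M\geq0$. Since $N_0$ is also traceless, $N_0=0$.

Thus on a small disc $\cO$ centered at $x_0$ we have $f>0$ and $v\cdot y\leq-\frac12f_0|y|^2$. All orbits of $v$ starting in $\cO$ converge to $x_0$, so $B$ is constant on $\cO$. Since $\w$ is bounded, we may use $\Phi(s)=s^2$ in Lemma~\ref{l:chain}, which gives $\diver(f\w^2v)=3|v|^2\w^2$ on $\cO$. Let $\eta\in C_c^\infty(\cO)$ be non-negative, radial and non-increasing. Then $v\cdot\n\eta\geq0$, and
\[
3\int\eta|v|^2\w^2=-\int f\w^2\,v\cdot\n\eta\leq0 .
\]
Hence $\w=0$ on $\cO$, and then $\xi=0$ on $\cO$ by \eqref{gradB}. Now $N$ is symmetric and traceless, so \eqref{lap} reads $\Delta P=-|N|^2$. A superharmonic function with an interior minimum is constant. Thus $P$ is constant and $N=0$ on $\cO$. Finally, \eqref{dU} can be written as
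\begin{equation}\label{dU0}
\p_XU=NX+(X\cdot\xi^\perp)\bnu,
\end{equation}
which shows that $U$ is constant on $\cO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zero}]
First we show that $P$ is constant. Since $\a=0$, we may add a constant to $P$ and assume that $\min P=0$. Suppose that the open set $D=\{P>0\}$ is not empty. Then $\p D$ is not empty either, and $U=0$ on $\p D$ by Lemma~\ref{l:min}. This is already a contradiction if $U$ has no zeros. In general, $\p D$ consists of rest points of $v$, so $D$ is invariant under the flow. Moreover, $B>0$ in $D$ and $B=0$ on $\p D$. Hence for all small $c>0$ the set $\{B=c\}\cap D$ is non-empty, compact and invariant. It contains a zero of $v$. By \eqref{N} this is a critical point of $P$, and at this point $0<P\leq c/2$. So $P$ has infinitely many critical values. Under either hypothesis of the theorem we conclude that $P$ is constant.

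Now $Nv=0$ by \eqref{N} and $v\cdot\xi^\perp=0$ by \eqref{cross}. In view of \eqref{dU0}, $U$ is constant along the orbits of $v$. If $U$ is not identically zero, let $e\neq0$ be one of its values, and let $x$ be any point with $U(x)=e$. The closure of the orbit of $x$ contains a zero $x_0$ of $v$, and $U(x_0)=e$. By Lemma~\ref{l:min}, $U=e$ in a neighborhood of $x_0$. At a suitable time the flow carries a neighborhood of $x$ into that neighborhood, so $U=e$ near $x$. Thus the set $\{U=e\}$ is open and closed, and it is the whole sphere.

If $U$ is real analytic, then so is $P$ by \eqref{e3}. A real analytic function on a compact manifold has only finitely many critical values \cite{ss}, which proves the last statement.
\end{proof}

\section{Summary and further discussion}\label{s:summary}

\subsection{Solutions with vorticity}
Table~\ref{table} combines our results with the examples of Section~\ref{s:examples}.

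\begin{table}[!ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$\a$ & $(-\infty,-1]$ & $(-1,0)$ & $0$ & $(0,2]$ & $(2,\infty)$\\
\hline
$H^1$ & yes, \eqref{ex:rot} & yes, \eqref{ex:psf} & open & no & yes, \cite{abe}\\
\hline
$C^1$ & yes, \eqref{ex:rot} & open & open$^*$ & no & yes, \cite{abe}\\
\hline
\end{tabular}

\medskip
{\footnotesize $^*$ There are none that are analytic or free of stagnation points.}
\medskip
\caption{Existence of 3D homogeneous solutions with nonzero vorticity.}\label{table}
\end{table}

For $-1<\a<0$ the shear flow \eqref{ex:psf} is an $H^1$-solution. So a proof of the conjecture in that range would have to use the regularity of the vorticity beyond $L^2$, which the arguments of Section~\ref{s:desc} never do. For $\a=0$ the proof of Theorem~\ref{t:zero} shows what a counterexample in $C^1$ would have to look like. Its pressure would be minimal along a ray of stagnation points, and would have a sequence of critical values decreasing to that minimum.

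\subsection{The Onsager-critical case}
A homogeneous field with a smooth profile has the critical regularity $B^{1/3}_{3,\infty}$ near the origin when $\a=\frac13$ in 2D and $\a=\frac23$ in 3D. In the plane, solutions of the critical degree exist, and the vanishing of their energy flux was traced in \cite{ls} to the Hamiltonian structure of the reduced ODE. In 3D the flux was shown to vanish in \cite{shv}, where a structural explanation was left as an open question. Theorem~\ref{t:main} supplies one. The flux through a sphere centered at the origin is $\frac12\int fB$. By Proposition~\ref{p:B} its density is identically zero for a topological reason, and this in turn forces the flow itself to vanish. A nonzero steady homogeneous flow of the critical degree must therefore fail to be locally in $H^1$ along at least one whole ray. It cannot be singular at the origin alone.

\end{document}
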